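\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bU}{\mathbf U}
\newcommand{\bB}{\mathbf B}
\newcommand{\bn}{\mathbf n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sv}{\mathsf v}
\newcommand{\sy}{\mathsf y}

\begin{document}

\title{A $t$-aspect subconvex bound for $\rm GL(3)$ $L$-functions via a Poincar\'e series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Hecke--Maass cusp form $\pi$ for $\rm SL(3,\Z)$ we prove
$$L(1/2+it,\pi)\ll_{\pi,\varepsilon}(1+|t|)^{123/208+\varepsilon},\qquad 123/208=0.5913\ldots$$
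The circle method is replaced by a Poincar\'e series attached to a localized Whittaker function. Its off-diagonal terms are treated by a mean square estimate and a spacing problem.
\end{abstract}
\maketitle

\section{Introduction and statement of result}

Fix a Hecke--Maass cusp form $\pi$ for $\rm SL(3,\Z)$, with Fourier coefficients $\lambda(m_1,m_2)$ scaled so that $\lambda(1,1)=1$. We study the growth on the critical line of
$$L(s,\pi)=\sum_{n\ge1}\lambda(1,n)n^{-s}\qquad(\operatorname{Re}s>1).$$

\begin{Theorem}\label{main}
For any $\varepsilon>0$,
$$L(1/2+it,\pi)\ll_{\pi,\varepsilon}(1+|t|)^{3/4-33/208+\varepsilon}.$$
\end{Theorem}

The convexity exponent $3/4$ was first lowered by Li \cite{Li}, who obtained $11/16$ for self-dual $\pi$. Her method needs non-negative central values. It has since given $3/5$ (Lin, Nunes and Qi \cite{LNQ}) and $4/7$ (Dasgupta, Leung and Young \cite{DLY}) for such forms. For general $\pi$, Munshi \cite{Mun} proved $11/16$ by the circle method, Aggarwal \cite{Agg} refined this to $27/40$, and Aggarwal, Leung and Munshi \cite{ALM} reached $5/8$ through a short second moment. Theorem \ref{main} improves on these three results. It falls short of the self-dual exponent $4/7$ and of the Weyl exponent $1/2$.

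Several ideas in the proof come from elsewhere. Localized vectors in the Kirillov model, and their use in a relative trace formula, are taken from Nelson \cite{Nel} and Nelson--Venkatesh \cite{NV}. The inner product that we compute is a form of the $\rm GL(3)$ Kuznetsov formula, which Blomer and Buttcane \cite{BB} applied in the spectral aspect. Exponential sums like \eqref{sketch} occur in \cite{ALM,DLY}. The unimodular matrices of Section \ref{second} go back to Bombieri and Iwaniec \cite{BI}; compare the recent papers \cite{HMSS,Han}.

We may suppose that $t$ is large and positive, replacing $\pi$ by its dual $\tilde\pi$ if necessary. By the approximate functional equation \cite[Theorem 5.3]{IK} and a partition of unity,
$$L(1/2+it,\pi)\ll 1+t^\varepsilon\sup_{N\le t^{3/2+\varepsilon}}\frac{|S(N)|}{N^{1/2}},\qquad S(N)=\sum_{n\ge1}\lambda(1,n)n^{-it}V(N/n),$$
where $V$ is real, is supported in $[1,1.01]$ and has bounded derivatives. Put $T=t/2\pi$ and
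$$X=T^{82/208},\qquad H=T^{44/208},\qquad R=T^{31/208},\qquad E=T^{12/208}.$$
These values solve the equations
\begin{equation}\label{param}
T=X^2H,\qquad E=H^4/X^2,\qquad (XH)^{1/2}/R=H/E,\qquad R^6=X^2H^{1/2}.
\end{equation}

\begin{Proposition}\label{mainprop}
If $X^3\le N\le t^{3/2+\varepsilon}$, then $S(N)\ll N^{1/2}X^{3/2}t^{\varepsilon}$.
\end{Proposition}

For $N<X^3$ the same bound follows from the Rankin--Selberg estimate $\sum_{n\le x}|\lambda(1,n)|^2\ll x$. Since $X^{3/2}=T^{123/208}$, Theorem \ref{main} follows.

\subsection*{Notations}
We write $e(x)=e^{2\pi ix}$. The value of $\varepsilon$ may change from line to line, and constants may depend on $\pi$ and $\varepsilon$. The symbol $A\lesssim B$ means $A\ll T^\varepsilon B$, and $A\asymp B$ means $A\ll B\ll A$. A quantity is negligible if it is $O_C(T^{-C})$ for all $C$, with rapid decay in any unbounded frequency variable. Throughout,
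$$M=N/T,\qquad Y=T^{1/2}/M\gtrsim1.$$

\section{Outline of the proof}

This section is only a guide. We take $N=T^{3/2}$ and all variables of generic size.

\subsubsection*{The Poincar\'e series}
We write $S(N)$ as the inner product of a cusp form with a Poincar\'e series and apply Cauchy--Schwarz. The diagonal contributes $X^3$ to $|S(N)|^2/N$. The other terms lead to
\begin{equation}\label{sketch}
\sum_{q,a\asymp H}\ \sum_{d,m\asymp HM}(d/m)^{it}\,e\Big(\frac{m\bar d}{q}\Big)e\Big(\frac{d\bar m}{a}\Big)\Phi_{q,a}(m/d),
\end{equation}
where $\Phi_{q,a}$ has oscillation of size $X$.

\subsubsection*{First application of Cauchy--Schwarz}
We keep $q,d$ outside and replace $\bar d$ by an arbitrary class modulo $q$. This produces two copies $(a,m)$, $(a',m')$ with $m\equiv m'\bmod q$. Poisson summation in $d$ gives a dual variable $\kappa\ll H^{1/2}$. The mean value theorem now bounds $|S(N)|^2/N$ by $X^3+T^2/X^2$. With our $X$ we must save a further factor $E$ in the squared sum. The terms with $\kappa=0$ allow a saving of at most $H^{1/2}$, so this arrangement cannot give an exponent below $7/12$.

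\subsubsection*{Second application of Cauchy--Schwarz}
A unimodular change of variables leaves sums of $(x'/x)^{it}\cK(x,x')$ over translates of lattices of index $q$. We cut the graph of the frequency of $\cK$ into $R^2$ boxes and apply Cauchy--Schwarz. The zero shift saves $R(H/X)^{1/2}=E$.

The translated lattice depends on $(a,a')$ only through $a'/a\bmod \kappa q$. It is therefore shared by about $H^{1/2}$ kernels $\cK$, and a counting argument shows that their boxes rarely meet. We combine this with square root cancellation, in mean square, in the differenced sums. The non-zero shifts then contribute no more than the zero shift, provided that $R^6\le X^2H^{1/2}$.

\section{Preliminaries on automorphic forms}

Let $G={\rm PGL}(3,\R)={\rm SL}(3,\R)$, $\Gamma={\rm SL}(3,\Z)$ and $\mathbf a(y)=\operatorname{diag}(y,1,1)$. Let $\bN$ be the upper unipotent group, $\bU=\{\bn\in\bN:\bn_{12}=0\}$, and let $\bB$ be the lower triangular group with positive diagonal. Haar measure on $\bN\bB$ is $d\bn\,db$, where $db$ is right invariant.

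For a smooth vector $\phi$ in the space of $\tilde\pi$, let $W$ be its Whittaker function for the character $e(\bn_{12}+\bn_{23})$. The Fourier expansion of $\phi$ gives
\begin{equation}\label{fourier}
\int_{\bU(\Z)\backslash\bU}\phi(ug)e(-u_{23})\,du=\sum_{n\ne0}\frac{\overline{\lambda(1,|n|)}}{|n|}W(\mathbf a(n)g).
\end{equation}
We use two facts about the restriction of $W$ to the upper left ${\rm GL}(2,\R)$; see \cite{JS} and \cite[Proposition 5]{Jac}. Here $\bN_2=\bN\cap{\rm GL}(2,\R)$. First, $\|\phi\|^2$ is a constant multiple of $\|W\|^2=\int_{\bN_2\backslash{\rm GL}(2,\R)}|W(h)|^2dh$. Second, every smooth function with the correct transformation under $\bN_2$ and compact support modulo $\bN_2$ is such a restriction.

Write the elements of $\bB$, up to scalars, as
$\left(\begin{smallmatrix}a_1&&\\x_1&1&\\x_3&x_2&a_3\end{smallmatrix}\right)$.
Call a function on $\bB$ \emph{adapted} if it has bounded support and bounded derivatives in the coordinates
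\begin{equation}\label{coords}
X^{1/2}(a_1-1),\quad X^{1/2}(a_3-1),\quad X^{3/2}(x_1-x_2),\quad Xx_2,\quad X^2x_3.
\end{equation}
Matrix multiplication shows that, in these coordinates, the group operations and their derivatives are bounded on bounded sets.

\begin{Lemma}\label{vector}
There are a smooth vector $\phi$ with $\|\phi\|^2\ll X^{-5/2}$ and a real adapted function $F$ such that $\omega(y)=\int_\bB W(\mathbf a(y)b)F(b)\,db$ satisfies
$$|\omega(1)|\gg X^{-11/2},\qquad y^j\omega^{(j)}(y)\ll_j X^{j/2-11/2}|y|^{1/2}\quad(y\neq0).$$
\end{Lemma}

\begin{proof}
Fix a non-negative bump function $w_0$ at the origin. For $h=\left(\begin{smallmatrix}\alpha_1&\\\zeta&\alpha_2\end{smallmatrix}\right)$ prescribe
$$W(h)=w_0(X^{1/2}(\alpha_1-1))\,w_0(X^{1/2}(\alpha_2-1))\,w_0(X^{3/2}\zeta).$$
Then $\|W\|^2\asymp X^{-5/2}$. Let $E_{ij}$ be the matrix units and $E_0=E_{21}+E_{32}$. We claim that
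\begin{equation}\label{invariance}
\|E_0W\|\ll X\|W\|,\qquad\|E_{31}W\|\ll X^2\|W\|.
\end{equation}

The elements $\sum E_{ij}E_{ji}$ and $\sum E_{ij}E_{jk}E_{ki}$ act by scalars. Order them with the upper triangular factors on the left, apply them to any Whittaker function $W'$ of $\tilde\pi$, and evaluate at $1$. A leftmost factor $E_{12}$ or $E_{23}$ becomes $2\pi i$, and a leftmost $E_{13}$ becomes $0$. We obtain
$$(E_0W')(1)=(P_2W')(1),\qquad (E_{31}W')(1)=((E_{21}P_1+P_3)W')(1),$$
with fixed polynomials $P_j$ of degree at most $j$ in $E_{11},E_{22}$. In the second identity $E_{31}$ comes from the term $3E_{12}E_{23}E_{31}$, and $E_{32}$ has been eliminated by means of the first identity.

Applying these identities to right translates of $W$, we see that $E_0W$ and $E_{31}W$ vanish on ${\rm GL}(2,\R)$ outside the support of $W$. At the points $h$ above, each factor $E_{11}$ or $E_{22}$ costs $X^{1/2}$ and $E_{21}$ costs $X^{3/2}$. Moreover
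$$\operatorname{Ad}(h)E_{31}=\alpha_1^{-1}E_{31},\qquad \operatorname{Ad}(h)E_0=\alpha_2^{-1}E_0+O(X^{-1/2})E_{21}+O(X^{-3/2})E_{31}.$$
This proves \eqref{invariance}.

The elements $c=\exp(c_1E_0+c_2E_{31})$ form a group. Every $b\in\bB$ is uniquely $hc$, and $db=j(h)\,dh\,dc_1dc_2$ for a smooth positive $j$. Put $F(hc)=j(h)^{-1}W(h)w_0(CXc_1)w_0(CX^2c_2)$, where $C$ is a large constant. This function is adapted. On its support $\|cW-W\|\le\frac12\|W\|$ by \eqref{invariance}, so $|\omega(1)|\gg X^{-3}\|W\|^2$. For the upper bound, move the derivatives onto $F$ and use Cauchy--Schwarz together with $\int|W(\mathbf a(y)hc)|^2dh=|y|\,\|W\|^2$.
\end{proof}

\section{Stationary phase and mean values}

Whenever we discard an integral without a stationary point, we use the following result \cite[Lemma 8.1]{BKY}.

\begin{Lemma}
Let $g$ be supported in an interval of length $\ell$, with $g^{(j)}\ll U^{-j}$. Suppose that $|f'|\ge\Lambda$ there, and that $f^{(j)}\ll ZQ^{-j}$ for $j\ge2$, where $Z\geq1$. Then, for all $C$,
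$$\int g(x)e(f(x))\,dx\ll_C \ell\big((Q\Lambda Z^{-1/2})^{-C}+(\Lambda U)^{-C}\big).$$
\end{Lemma}

We also need some classical inequalities; see \cite[Chapters 7--9]{IK}.

\begin{Lemma}\label{tools}
\begin{enumerate}
\item Let $|f''|\asymp\Lambda$ on an interval of length $U$ that supports a weight $g$ of bounded variation. Then $\int ge(f)\ll\Lambda^{-1/2}$ and $\sum_n g(n)e(f(n))\ll U\Lambda^{1/2}+\Lambda^{-1/2}$.
\item If the real numbers $\xi_n$ are $\delta$-separated, then $\int_{-Z}^Z|\sum c_ne(y\xi_n)|^2dy\ll(Z+\delta^{-1})\sum|c_n|^2$.
\item If $J\ge1$ and each interval of length $1/J$ in $\R/\Z$ contains at most $n_0$ of the points $\vartheta$, then $\sum_\vartheta|\sum_{|j|\le J}c_je(j\vartheta)|^2\ll Jn_0\sum|c_j|^2$.
\item If $c_u$ is supported on $u\ll U$ and $1\le L\le U/q$, then
$$\sum_{b\bmod q}\Big|\sum_{u\equiv b\,(q)}c_u\Big|^2\ll\frac U{qL}\sum_{|n|<L}\Big|\sum_uc_{u+qn}\overline{c_u}\Big|.$$
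\end{enumerate}
\end{Lemma}

\section{Application of a Poincar\'e series}

For $g=\bn\,\mathbf a(x/T)b$ with $\bn\in\bN$, $x=\bn_{12}>0$ and $b\in\bB$, put
$$\mathcal F(g)=e(\bn_{23}+T\log x)V(Mx)F(b),$$
and let $\mathcal F=0$ elsewhere. This function has compact support modulo $\bU$. Set
$$P(g)=\sum_{\gamma\in\bU(\Z)\backslash\Gamma}\mathcal F(\gamma g).$$

\subsection{Unfolding}
By \eqref{fourier},
$$\langle\phi,P\rangle=\sum_{n\ne0}\frac{\overline{\lambda(1,|n|)}}{|n|}\int e(nx-T\log x)V(Mx)\,\omega\Big(\frac{nx}T\Big)\frac{T^2}{x^2}\,dx.$$
Only positive $n\asymp N$ matter. For these we put $x=Ty/n$ and apply stationary phase at $y=1$ \cite[Proposition 8.2]{BKY}. By Lemma \ref{vector} the error in each term is $O(X/T)$ times $T^{1/2}|\omega(1)\lambda(1,n)|$. Hence
$$|\langle\phi,P\rangle|=T^{1/2}|\omega(1)|\,\big(|S(N)|+O(NX/T)\big).$$
Cauchy--Schwarz gives $|S(N)|^2\ll T^{-1}X^{17/2}\|P\|^2+NX^3$.

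Let $V_1(x)=V(x)/x^2$ and $f(b')=X^{11/2}\int F(b'b)F(b)\,db$. The function $f$ is adapted. For $\gamma\in\Gamma$ write $\gamma\bn=\bn'\beta$, with $\bn'\in\bN$ and $\beta$ lower triangular, and put $x'=\bn'_{12}$. Unfolding shows that $\|P\|^2$ is $X^{-11/2}N^2$ times the sum over $\gamma\in\bU(\Z)\backslash\Gamma$ of the integral over $\bU(\Z)\backslash\bN$ of
\begin{equation}\label{integrand}
f\big(\mathbf a(x'/T)^{-1}\beta\,\mathbf a(x/T)\big)V(Mx')V_1(Mx)\,e\big(\bn'_{23}-\bn_{23}+T\log(x'/x)\big).
\end{equation}
If $\gamma_{31}=\gamma_{32}=0$, the support of $f$ and the integral over $\bU$ force $\gamma\in\bN(\Z)$. The support of $V$ then forces $\gamma_{12}=0$, and this term is $O(1/M)$. On the remaining cosets $\bU(\Z)$ acts freely from the right. Therefore
\begin{equation}\label{reduction}
|S(N)|^2\ll NX^3(1+M|\mathcal G|),\qquad\mathcal G=\sum_\gamma I(\gamma).
\end{equation}
Here $I(\gamma)$ is the integral of \eqref{integrand} over $\bN$, and $\gamma$ runs over the double cosets in $\bU(\Z)\backslash\Gamma/\bU(\Z)$ with $(\gamma_{31},\gamma_{32})\ne(0,0)$. We must prove that $\mathcal G\lesssim1/M$.

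\subsection{Coordinates}
Put $\gamma'=\gamma^{-1}$, and let the bottom rows of $\gamma$ and $\gamma'$ be $(D_1,-h_1,*)$ and $(D_2,-h_2,*)$. Write
$\beta=\left(\begin{smallmatrix}b_1&&\\p_1&b_2&\\D_1&p&b_3\end{smallmatrix}\right)$ with $b_1b_2b_3=1$.
Comparing entries in $\gamma\bn=\bn'\beta$ and in $\gamma'\bn'=\bn\beta^{-1}$ gives
\begin{gather*}
D_1x=h_1+p,\qquad D_2x'=h_2-b_1p,\qquad p_1p=D_2+b_2D_1,\\
D_1\bn'_{23}=\gamma_{21}-p_1,\qquad D_2\bn_{23}=\gamma'_{21}+p_1b_3,\qquad b_3=D_1\bn_{13}-h_1\bn_{23}+\gamma_{33}.
\end{gather*}
On the support of \eqref{integrand} we have $b_i\asymp1$ and $p\ll1/X$. So $D_i=0$ would imply $h_i=0$, which is excluded. Put
$$v=D_2/D_1,\qquad \tilde p=p_1/D_2,\qquad\mu=b_3/b_2,\qquad\tau=p\tilde p-1.$$
We use $(p,\tilde p,\mu)$ as variables of integration. Then $b_2=v\tau$, $b_1=1/(\mu b_2^2)$, $d\bn=D_1^{-2}\mu b_2^2\,dp\,d\tilde p\,d\mu$, and
$$\bn'_{23}-\bn_{23}=\frac{\gamma_{21}}{D_1}-\frac{\gamma'_{21}}{D_2}-\tilde pv(1+\mu\tau),\qquad w:=\frac x{x'}=\frac{v(h_1+p)}{h_2-b_1p}.$$
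By \eqref{coords}, on the support we have $|w-1|\le0.01$, $h_1\ll H$ and
\begin{equation}\label{support}
\mu=1+O(X^{-1/2}),\qquad b_2^3=w+O(X^{-1/2}),\qquad\tilde pv(h_1+p)=T\big(p+O(X^{-3/2})\big).
\end{equation}
Multiplying the last relation by $p$ gives
\begin{equation}\label{sumh}
wh_2+b_2h_1=Tp^2+O(T|p|X^{-3/2}).
\end{equation}

Since $I(\gamma^{-1})=\overline{I(\gamma)}$, we may assume $h_2\ge h_1$. The right side of \eqref{sumh} is at least $-O(T/X^3)=-o(1)$. If $h_2\le0$, it follows that $h_1=h_2=0$ and $p\ll X^{-3/2}$. Then $D_1\ll MX^{-3/2}=o(1)$, which is impossible. So $1\le h_2\ll H$ and $|h_1|\le1.1h_2$. We restrict to a dyadic range $h_2\asymp H_2$ and put $\delta_2=H_2/H$. Then $p\ll(H_2/T)^{1/2}$.

\subsection{The double cosets}
Write $(D_1,h_1)=r(d,a_1)$ and $(D_2,h_2)=r'(m,a)$, with primitive vectors and $r,r'>0$. Choose matrices
$$g_1=\begin{pmatrix}A_1&B_1\\d&-a_1\end{pmatrix},\qquad g_2=\begin{pmatrix}A_2&\bar m\\-m&a\end{pmatrix}$$
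in the upper left ${\rm SL}(2,\Z)$, with $0\le\bar m<a$. The bottom rows of $g_2\gamma g_1^{-1}$ and of its inverse begin with $(0,r)$ and $(0,-r')$. Computing cofactors, we find that $r'=r$ and that the first column of $g_2\gamma g_1^{-1}$ is $(1,0,0)^{\rm t}$. Hence the double cosets with given $D_i,h_i$ are represented, once each, by
$$\gamma=g_2^{-1}\begin{pmatrix}1&c_0&0\\0&\alpha&*\\0&r&\bar\alpha\end{pmatrix}g_1,\qquad c_0\bmod r,\quad\alpha\in(\Z/r\Z)^\times.$$
We have $D_2=-\gamma_{21}h_1-\gamma_{22}D_1$, and symmetrically for $D_1$. So for $h_1\ne0$,
\begin{equation}\label{arith}
\begin{split}
\frac{\gamma_{21}}{D_1}-\frac{\gamma'_{21}}{D_2}+\frac v{h_1}-\frac1{vh_2}&=-\frac{\gamma_{22}}{h_1}+\frac{\gamma'_{22}}{h_2}\\
&=\frac{m(c_0a_1-B_1)}{h_1}-\frac{d\bar m}{ra}+\frac{\alpha A_2}r+\frac{\bar\alpha(dc_0+A_1)}r.
\end{split}
\end{equation}

\subsection{The terms with $h_1=0$}
Here \eqref{sumh} gives $|p|\asymp(H_2/T)^{1/2}$ and $w=v^2/(Th_2)+O((X\delta_2)^{-1/2})$. So $b_2$ lies in an interval of length $O((X\delta_2)^{-1/2})$. In the variables $(p,b_2,\mu)$ the measure is $|D_1D_2p|^{-1}\mu b_2^2\,dp\,db_2\,d\mu$.

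For fixed $b_2,\mu$, the amplitude has bounded variation in $p$, and the phase is $C/p+T\log((h_2-b_1p)/|p|)$ plus a constant, for some $C$. The first two derivatives of the phase in $\log|p|$ add up to $-T+O(T|p|)$. The first and second derivative tests therefore give
$$I(\gamma)\ll|D_1D_2|^{-1}X^{-1}(\delta_2T)^{-1/2}.$$
In this case $r=|D_1|$ divides both $h_2$ and $D_2\asymp MH_2$, so there are $O(MH_2^2)$ double cosets for each $D_1$. The total is $\lesssim HX^{-1}T^{-1/2}\ll1/M$.

\subsection{The terms with $h_1\neq0$}
Fix the sign of $h_1$ and a dyadic range $q:=|h_1|\asymp H_1\ll H_2$. Put
$$\delta_1=H_1/H,\qquad A=H_2/r,\qquad D=H_1M/r.$$
Then $a\asymp A$ and $|d|\asymp D$, and $d$ has the sign of $h_1$. By Mellin inversion, $V(Mx/w)V_1(Mx)=\int\tilde V(\xi,w)(Mx)^{i\xi}d\xi$, where $\tilde V$ is smooth in $w$ and decays rapidly in $\xi$. For fixed $\xi$ define
\begin{gather*}
\Phi_a(v)=\iiint f(\cdots)\,\tilde V(\xi,w)|h_1+p|^{i\xi}\mu b_2^2\,e(\Psi)\,dp\,d\tilde p\,d\mu,\\
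\Psi=-\tilde pv(1+\mu\tau)+T\log\frac{h_2-b_1p}{|h_1+p|}-\frac v{h_1}+\frac1{vh_2}.
\end{gather*}
The argument of $f$ is the one in \eqref{integrand}; it depends on $D_1,D_2$ only through $v$. Let $\chi_a(m)=e(\alpha(1-m\bar m)/ra)$. By \eqref{arith},
\begin{equation}\label{Gbound}
\mathcal G\lesssim\frac1M+\max_{H_1,H_2}\sum_{r\ll H_1}\frac r{(H_1M)^2}\sup\sum_{q\asymp H_1,\ r\mid q}\Sigma_q,
\end{equation}
where
$$\Sigma_q=\sum_{|d|\asymp D}\sum_{c\in\mathcal R(d)}\Big|\sum_{a}\sum_{(m,a)=1}\chi_a(m)\,e\Big(\frac{cm}q-\frac{d\bar m}{ra}-T\log m\Big)\Phi_a\Big(\frac md\Big)\Big|.$$
Here $\mathcal R(d)$ is a set of at most $r$ classes modulo $q$, and $a$ runs over a set of integers $\asymp A$ that may depend on $q$. The supremum is over $\xi$, $\alpha$, the sign of $h_1$ and these sets.

\section{Analysis of the integrals}

Put
$$Z=\frac{(TH_2)^{1/2}}{H_1}=\frac{X\delta_2^{1/2}}{\delta_1}\gg X,\qquad B=\frac{TH_1^{3/2}}{X^4H_2^{5/2}}.$$
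For real $\eta$, let $\tau_0=\tau_0(\eta)\ge-1$ have the sign of $h_1$ and satisfy
$$(1+\tau_0)\,\sv=\eta^2,\qquad\text{where}\quad\sv=\sv(\eta)=\Big(\frac{H_1}{H_2|\tau_0|}\Big)^{3/2}.$$
Put $\sy(\eta)=\eta(\tau_0-1)$. We restrict $\eta$ to the set $\mathcal I$ on which $\sv\asymp1$ and $\tau_0\le2$. This set consists of at most two bounded intervals. Differentiation gives $\sv'=6\eta/(3+\tau_0)$ and
\begin{equation}\label{derivs}
\sy'=-\frac{3+2\tau_0+3\tau_0^2}{3+\tau_0},\qquad(\sy\sv^{1/2})'=-2\sv^{1/2},\qquad(\sy\sv^{-1/6})'=-\frac{2+2\tau_0+4\tau_0^2}{3+\tau_0}\,\sv^{-1/6}.
\end{equation}
All three derivatives in \eqref{derivs} have absolute value $\asymp1$ on $\mathcal I$. We write $\widehat\Phi(y)=\int\Phi(v)e(-y\log|v|)\,dv/|v|$.

\begin{Lemma}\label{kernel}
We have $\widehat\Phi_a(y)\lesssim B$, and $\widehat\Phi_a(y)$ is negligible unless $y\lesssim Z$. For $1\le R'\le(X\delta_2)^{1/2}$ we can write $\Phi_a=\sum_\eta\Phi_{a,\eta}$, where $\eta$ runs over a $1/R'$-separated subset of $\mathcal I$, with the following properties. Put
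$$v_{a,\eta}=\Big(\frac q{ra}\Big)^{1/2}\Big(\frac{H_2}{H_1}\Big)^{3/2}\sv(\eta),\qquad y_{a,\eta}=Z\Big(\frac{H_1A}{qa}\Big)^{1/4}\sy(\eta).$$
Then $\Phi_{a,\eta}$ is supported on $|v|=v_{a,\eta}(1+O(1/R'))$. Moreover $\widehat\Phi_{a,\eta}(y)\lesssim B$, and $\widehat\Phi_{a,\eta}(y)$ is negligible unless $y-y_{a,\eta}\lesssim Z/R'$.
\end{Lemma}

\begin{proof}
Define $\eta$ by $p=\operatorname{sgn}(h_1)\,\eta\,T^{-1/2}q^{3/4}h_2^{-1/4}(H_2/H_1)^{3/4}$. By \eqref{support} we have $|\tau|\le1.2$, $|\tau|\asymp H_1/H_2$ and
\begin{equation}\label{curve}
v^2\tau^3=\frac{h_1}{h_2}\big(1+O(X^{-1/2})\big),\qquad\frac{q^{3/2}}{Th_2^{1/2}}\,\frac{1+\tau}{|\tau|^{3/2}}=p^2+O(|p|X^{-3/2}).
\end{equation}
Without its error term, the second equation defines $\tau_0(\eta)$. Its left side has derivative of size $H_2^2/(TH_1)$ in $\tau$. Hence
$$\tau-\tau_0(\eta)\ll|p|X^{-3/2}TH_1H_2^{-2}\ll|\tau|(X\delta_2)^{-1/2}.$$
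Thus $|v|=v_{a,\eta}(1+O((X\delta_2)^{-1/2}))$. Also, for fixed $p$, the variable $\tilde p=(1+\tau)/p$ lies in an interval of length $O(X^{-3/2}TH_1H_2^{-2})$.

Now fix $p,\tilde p,\mu$ and consider the integral over $\log|v|$ in $\widehat\Phi_a(y)$. Its amplitude is supported in an interval of length $O(X^{-1/2})$ and has $j$th derivative $O(X^{j/2})$. From \eqref{support} and \eqref{curve} we get $(v\partial_v)^j\Psi\ll Z$ for $j\geq1$, and
$$v\partial_v\Psi=\frac T{h_1}\big(p(\tau-1)+O(X^{-3/2})\big),\qquad(v\partial_v)^2\Psi=-\frac T{h_1}\big(p(1+5\tau)+O(X^{-3/2})\big).$$
Since $TX^{-3/2}/H_1=Z(X\delta_2)^{-1/2}\gg Z^{1/2}$, this integral is negligible unless $y-y_{a,\eta}\lesssim Z(X\delta_2)^{-1/2}$. By \eqref{derivs}, this condition confines $p$ to a set of measure $\lesssim X^{-3/2}$.

In all cases the integral is $O(X^{-1/2}(H_1/H_2)^{1/2})$. For $|\tau|>1/10$ this is the trivial bound. For $|\tau|\le1/10$ we have $|p|\asymp(H_2/T)^{1/2}$, and the second derivative test gives $O(Z^{-1/2})$, which is enough. Multiplying by the measures of the ranges of $p$, $\tilde p$ and $\mu$ gives $B$. To obtain $\Phi_{a,\eta}$, split the $p$-integral into ranges on which $\eta$ varies by $O(1/R')$.
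\end{proof}

\section{Cauchy--Schwarz and Poisson summation: first application}

Apply Cauchy--Schwarz to $\Sigma_q$, extend $c$ to all classes modulo $q$, and insert a smooth majorant $W_0(d/D)$. Open the square and apply Poisson summation in $d$. The frequencies that occur are $\kappa/(raa')$ with
\begin{equation}\label{kappa}
\kappa\equiv a'\bar m-a\bar m'\pmod{aa'}.
\end{equation}
A \emph{datum} $\fd$ consists of $a,a'\asymp A$, reduced classes $m\bmod a$ and $m'\bmod a'$, and an integer $\kappa$ satisfying \eqref{kappa}. We obtain
\begin{equation}\label{firstCS}
\Sigma_q^2\ll rDq\sum_\fd|\Omega(q,\fd)|,\qquad\Omega(q,\fd)=\sum_{m\equiv m'\,(q)}\chi_a(m)\overline{\chi_{a'}(m')}\,e\Big(T\log\frac{m'}m\Big)\cK(m,m').
\end{equation}
Here $m,m'\asymp AM$ run through the classes specified by $\fd$, and
$$\cK(m,m')=\int W_0\Big(\frac\zeta D\Big)\Phi_a\Big(\frac m\zeta\Big)\overline{\Phi_{a'}\Big(\frac{m'}\zeta\Big)}\,e\Big(-\frac{\kappa\zeta}{raa'}\Big)d\zeta.$$
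By Lemma \ref{kernel}, this is negligible unless
$$\kappa\lesssim K_0:=\frac{H_2^2Z}{H_1M}=H^{1/2}Y\delta_2^{5/2}\delta_1^{-2}.$$
Note that $K_0\gtrsim H_1^{1/2}$. Put $\Omega_0=DB^2MZ$.

\begin{Proposition}\label{Omega}
We have $\sum_q\sum_\fd|\Omega(q,\fd)|\lesssim\Omega_0A^2K_0H/E$.
\end{Proposition}

This implies Proposition \ref{mainprop}. Indeed, there are $O(H_1/r)$ values of $q$, so \eqref{firstCS} gives
$$\frac r{(H_1M)^2}\sum_q\Sigma_q\lesssim\frac{H_2^2ZB}{rMH_1^{1/2}}\Big(\frac HE\Big)^{1/2}=\frac{T^{3/2}}{rMX^4}\Big(\frac HE\Big)^{1/2}=\frac1{rM}$$
by \eqref{param}. Now apply \eqref{Gbound} and \eqref{reduction}. The rest of the paper proves Proposition \ref{Omega}.

\subsection{Diagonal and exceptional terms}
For given $a,a',\kappa$ there are at most $(a,a')$ data, and none unless $(a,a')\mid\kappa$. So each pair $(a,a')$ has $O(K)$ data with $0<|\kappa|\le K$. If $\kappa=0$, then $a=a'$.

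Split $\Omega$ according to the class of $m$ modulo $q$, and apply Cauchy--Schwarz in this class and in $\zeta$. Plancherel's theorem and Lemma \ref{tools}(2) give
$$\Omega(q,\fd)\lesssim DB^2M\Big(Z+\frac{M((a,q)+(a',q))}q\Big)\lesssim\Omega_0\Big(1+\frac{(a,q)+(a',q)}{H_2^{1/2}}\Big).$$
Summed over all $q$ and $\fd$, the second term gives $\lesssim\Omega_0A^2K_0H^{1/2}$, which is acceptable. We may therefore discard any set of $\lesssim A^2K_0H/E$ pairs $(q,\fd)$. We discard those with $|\kappa|\le K_0/E$ and those with $a=a'$.

For the remaining pairs write $q=q_0q_1$, where $q_1$ is the largest divisor of $q$ coprime to $r\kappa aa'$. Then $r\mid q_0$ and $(q_0,q_1)=1$. Since $q_0$ divides a power of $r\kappa aa'$,
\begin{equation}\label{fewq}
\text{for given $\fd$ and $q_1$ there are $\lesssim1$ values of $q_0$.}
\end{equation}
So we may also discard the pairs with $q_1\le H/E$. In particular, we may assume $A\gg H_1/r\gg H/E$.

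\subsection{Pieces of the kernel}\label{pieces}
Decompose $\Phi_a$ and $\Phi_{a'}$ by Lemma \ref{kernel}. Split the $\zeta$-integral smoothly into ranges $\zeta=\zeta_0(1+O(1/R'))$, and put $\sigma=\kappa\zeta_0/(raa')$. After Mellin inversion, the $\zeta$-integral shows that the piece indexed by $(\eta,\eta',\sigma)$ is negligible unless
\begin{equation}\label{stationary}
y_{a',\eta'}-y_{a,\eta}-\sigma\lesssim Z/R'.
\end{equation}
By \eqref{derivs}, $\lesssim R'^2$ pieces remain. Each is supported on
\begin{equation}\label{position}
m=|\zeta_0|v_{a,\eta}\big(1+O(1/R')\big),\qquad m'=|\zeta_0|v_{a',\eta'}\big(1+O(1/R')\big).
\end{equation}
Each is $\lesssim DB^2Z/R'$, by Cauchy--Schwarz and Plancherel.

\subsection{Small values of $N$}
The divisor bound gives
\begin{equation}\label{count}
\#\{1\le a,a'\le A,\ |u|,|u'|\le U:\ au\equiv a'u'\bmod q\}\lesssim A^2+AU+A^2U^2/q.
\end{equation}
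Suppose that $Y\delta_2^{1/2}>R$. Take $R'=\min((X\delta_2)^{1/2},MH_1^{-1/2})$ and $U=M/R'$. Then $H_1^{1/2}\le U\ll H/E$ by \eqref{param}.

Two solutions of $m\equiv m'\bmod q$ in \eqref{position} differ by $(au,a'u')$, with $u,u'\ll U$ and $au\equiv a'u'\bmod q$. Estimating each piece trivially and using \eqref{count}, we get
$$\sum_\fd|\Omega(q,\fd)|\lesssim DB^2ZR'\cdot K_0A^2U^2/q=\Omega_0A^2K_0U/q.$$
The sum over $q$ is acceptable. From now on we assume $Y\delta_2^{1/2}\le R$.

\section{Cauchy--Schwarz and Poisson summation: second application}\label{second}

Fix the sign of $\kappa$ and dyadic ranges $|\kappa|\asymp K$ and $q_1\asymp Q$. Put
$$\nu=\frac K{K_0},\qquad\Theta=\frac HQ,\qquad Z'=Z+\frac T{KM},\qquad U=\frac MR,\qquad s_0=\frac{RM}{Z'},\qquad J=\frac{H_1Z'}M.$$
We have $T/(K_0M)=Z(H_1/H_2)^3$. Our reductions therefore give
\begin{equation}\label{ranges}
E^{-1}\ll\nu\lesssim1,\qquad r/\delta_1\ll\Theta\ll E,\qquad Z'\lesssim Z/\nu,\qquad J\lesssim H^{1/2}Y\delta_2^{1/2}/\nu.
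\end{equation}
They also give $M\gg Q$, $U\gg Q^{1/2}$, $s_0\ll U$ and $R\le(X\delta_2)^{1/2}$. We use \S\ref{pieces} with $R'=R$. All tolerances in this section are understood up to a factor $T^\varepsilon$.

\subsection{A unimodular change of variables}
Choose integers with $\tilde mm+\tilde aa=\tilde m'm'+\tilde a'a'=1$ and $\kappa=a'\tilde m-a\tilde m'$. Define $k,k'$ by
$$\begin{pmatrix}a&-\tilde m\\m&\tilde a\end{pmatrix}\begin{pmatrix}\tilde a'&\tilde m'\\-m'&a'\end{pmatrix}=\begin{pmatrix}k'&-\kappa\\ *&-k\end{pmatrix}.$$
Then
$$\kappa m=ak+a',\qquad\kappa m'=a'k'-a,\qquad kk'\equiv-1\pmod\kappa.$$
Thus $\fd$ is determined by $a,a',\kappa$ and the class $k_0$ of $k$ modulo $\kappa$. As $m,m'$ run through their classes, $x=k/\kappa$ and $x'=k'/\kappa$ run through $k_0/\kappa+\Z$ and $-\overline{k_0}/\kappa+\Z$. With $z=a'/a$ we have $m=ax(1+z/k)$ and $m'=a'x'(1-1/(zk'))$. The congruence $m\equiv m'\bmod q_1$ becomes
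\begin{equation}\label{line}
k+1\equiv\rho(k'-1)\pmod{q_1},\qquad\rho\equiv a'\bar a.
\end{equation}

We attach three weights to $(q,\fd)$. Let $g=(a,a',q_0)$ and $\fe=(k+1,\kappa)=(k'-1,\kappa)$. Let $\cN$ be the number of points of the lattice $\Lambda_\rho=\{(j,j'):j'\equiv\rho j\bmod q_1\}$ with $|j|,|j'|\le q_1^{1/2}$. A square of side $q_1^{1/2}$ contains at most $\cN$ points of any translate of $\Lambda_\rho$. We claim that
\begin{equation}\label{weights}
\sum_{q,\fd}q_0g\cN\fe\lesssim H_1KA^2.
\end{equation}
Fix $a\ne a'$. The congruence $ak_0+a'\equiv0\bmod\kappa$ forces $\fe\mid a-a'$. For given $\fe$ and $\kappa$ it has at most $(a,\kappa/\fe)$ solutions $k_0$. Hence $\sum_{\kappa,k_0}\fe\lesssim K$. Next, for fixed $q_1$, \eqref{count} gives
$$\sum_{g\ll H_1/Q}g\sum_{g\mid a,\,g\mid a'}\cN\lesssim A^2+AH_1Q^{-1/2}\ll A^2,$$
because $(HE)^{1/2}\le H/E\ll A$. Together with \eqref{fewq}, this proves \eqref{weights}.

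\subsection{Boxes}
Let
$$\cK^*(x,x')=\cK(m,m')\,e\Big(T\log\Big(1-\frac1{zk'}\Big)-T\log\Big(1+\frac zk\Big)\Big).$$
Multiplicative convolution with $\Phi_a$ has operator norm $\lesssim B$, and $\Phi_{a'}$ has norm $\lesssim BZ^{1/2}$ in $L^2(dv/|v|)$. Hence $\|\cK^*\|_2\lesssim DB^2Z^{1/2}M$.

Fix a real bump function $\psi$ with $\int\psi^2=1$, and put $\psi_I(x)=\psi(x/U-I)$ for real $I$. Expand $\psi_I(x)\psi_{I'}(x')\cK^*(x,x')$ as a Fourier integral in $e(\theta x-\theta'x')$. By \eqref{position}, Mellin inversion and integration by parts, the piece $(\eta,\eta',\sigma)$ contributes only within $(1,1,s_0^{-1},s_0^{-1})$ of the point
\begin{equation}\label{centre}
(I,I',\theta,\theta')=\Big(\frac k{\kappa U},\ \frac{k'}{\kappa U},\ \frac\kappa k\Big(y_{a,\eta}+\frac{Tz}k\Big),\ \frac\kappa{k'}\Big(y_{a',\eta'}-\frac T{zk'}\Big)\Big),
\end{equation}
where now $|k|=|\sigma|ra'v_{a,\eta}$ and $|k'|=|\sigma|ra\,v_{a',\eta'}$. Tile $\R^4$ by boxes with sides $1,1,s_0^{-1},s_0^{-1}$. The \emph{boxes of} $(q,\fd)$ are those that meet one of these neighbourhoods. There are $\lesssim R^2$ of them. Each is counted once, and we label it by one piece that gives rise to it.

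Insert $1=\iint\psi_I(x)^2\psi_{I'}(x')^2\,dI\,dI'$ into $\Omega$. Use the Fourier expansion, and apply Cauchy--Schwarz and Plancherel. This bounds $|\Omega|^2$, up to a negligible error, by $\|\cK^*\|_2^2$ times the integral over the boxes of
$$\Big|\sum_{m\equiv m'\,(q)}\chi_a(m)\overline{\chi_{a'}(m')}\psi_I(x)\psi_{I'}(x')\,e\Big(T\log\frac{x'}x+\theta x-\theta'x'\Big)\Big|^2.$$
Split $x,x'$ into classes modulo $q_0$. The factors $\chi$ are constant on these classes, because $r\mid q_0$. At most $q_0g$ pairs of classes satisfy $m\equiv m'\bmod q_0$. Apply Cauchy--Schwarz to these pairs, and then extend the sum to all pairs. Finally, majorize the two frequency intervals of each box by non-negative functions with Fourier transform supported in $[-s_0,s_0]$. We get
\begin{equation}\label{secondCS}
\Omega(q,\fd)\lesssim\frac{DB^2Z^{1/2}Z'}R\Big(q_0g\sum_{\text{boxes}}\mathcal Q\Big)^{1/2},
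\end{equation}
where, for a box with base square $\square$ and central frequencies $\theta,\theta'$,
$$0\le\mathcal Q=\iint_\square\sum_{s,s'}W_1\Big(\frac s{s_0}\Big)W_1\Big(\frac{s'}{s_0}\Big)e(\theta s-\theta's')\,\mathcal A(s,s')\,dI\,dI'.$$
Here $W_1$ is bounded, the shifts satisfy
\begin{equation}\label{shifts}
|s|,|s'|\le s_0,\qquad q_0\mid s,\qquad q_0\mid s',\qquad s\equiv\rho s'\pmod{q_1},
\end{equation}
and, with $f_s(x)=T\log(1+s/x)$,
$$\mathcal A(s,s')=\sum_{x,x'\text{ with }\eqref{line}}\psi_I(x)\psi_I(x+s)\psi_{I'}(x')\psi_{I'}(x'+s')\,e(f_{s'}(x')-f_s(x)).$$
The point of this construction is that $\mathcal A$ depends on $\fd$ only through $\kappa$, $k_0$ and $\rho$.

\subsection{The terms with $ss'=0$}
Clearly $\mathcal A(0,0)\ll\cN U^2/Q$. If $s=0\ne s'$, then $q\mid s'$, and there are $\ll s_0/q\ll T^{15/208}/Y$ such shifts. For them the sum over $x$ equals $U/q_1+O(1)$. Lemma \ref{tools}(1) gives
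$$\mathcal A(0,s')\ll\frac UQ\big(U\Lambda^{1/2}+\Lambda^{-1/2}+Q\big),\qquad T^{-72/208}\lesssim\Lambda=\frac{T|s'|}{M^3}\ll Y^2T^{-51/208}.$$
Since $U=T^{73/208}/Y$, these shifts contribute $O(U^2/Q)$ to $\mathcal Q$. The case $s'=0\neq s$ is the same. By \eqref{fewq}, we conclude that
\begin{equation}\label{mainerror}
\sum_{q,\fd}\frac1{\cN\fe}\sum_{\text{boxes}}\mathcal Q\lesssim KA^2M^2+\mathcal E,
\end{equation}
where $\mathcal E$ is the absolute value of the contribution of $ss'\ne0$.

By Cauchy--Schwarz, $\mathcal E\ll\sum_{q_0,q_1}(\mathcal V\mathcal M)^{1/2}$ with
\begin{align*}
\mathcal V&=\sum_{\kappa,k_0}\frac1\fe\sum_\rho\iint_{I,I'\asymp R}\sum_{ss'\ne0}|\mathcal A(s,s')|^2\,dI\,dI',\\
\mathcal M&=\sum_{\kappa,k_0}\sum_\rho\frac1{\cN^2}\sum_\square\sum_{s,s'}\Big|\sum e(\theta s-\theta's')\Big|^2.
\end{align*}
In both sums $(\kappa,q_1)=1$, $\rho$ runs over the units modulo $q_1$, and the shifts satisfy \eqref{shifts}. The innermost sum in $\mathcal M$ is over all boxes with base $\square$ of all pairs $(q,\fd)$ with the given $q_0,q_1,\kappa,k_0,\rho$. Put
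$$\Delta=s_0^2Q/H_1^2\asymp s_0^2/(q_0^2q_1).$$

\subsection{The mean square}

\begin{Lemma}\label{variance}
We have $\mathcal V\lesssim K^2M^2\Delta\,\Theta^{1/2}\nu^{-2}$.
\end{Lemma}

\begin{proof}
We may assume that $s_1=s_0/q_0\ge1$. Majorize the ranges of $I,I'$ smoothly and open the square. Each side produces a function
$$G_{s,u}(x)=w_{s,u}(x)\,e(f_s(x)-f_s(x+u)),$$
where $w_{s,u}(x)$ is supported on $x\asymp M$, $u\ll U$ and satisfies $\partial_x^i\partial_u^jw\ll M^{-i}U^{-j}$. The two sides are linked only by the congruence
$$(\bar\kappa(k+1),s,u)\equiv\rho\,(\bar\kappa(k'-1),s',u')\pmod{q_1}.$$
Let $\mathbf G$ be the function on $(\Z/q_1\Z)^3$ obtained by summing $G_{s,u}(x)$ over each class of $(\bar\kappa(k+1),s,u)$. Let $\Pi$ be the orthogonal projection that averages over multiplication by units. By Cauchy--Schwarz, $\mathcal V$ is bounded by a constant times
\begin{equation}\label{projection}
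q_1\sum_{\kappa,k_0}\fe^{-1}\|\Pi\mathbf G\|^2
\end{equation}
plus the analogous sum formed with $k'-1$. The two sums are treated in the same way.

\emph{Non-oscillating terms.} The average of $\#\{s\ne0:s\equiv b\}$ over an orbit of classes $b$ is $\lesssim s_1/q_1$. So the terms with $u=0$ contribute $\lesssim K^2M^2s_1^2/q_1\asymp K^2M^2\Delta$ to \eqref{projection}.

Split the other terms smoothly into dyadic ranges $|u|\asymp U_1$, and put $\Xi=T|s|U_1/M^3$. Note that $\Xi\ll T/(MZ')\le K$. Terms with $\Xi M\le T^\varepsilon$ exist only if $Y\lesssim1$, and they involve $\lesssim1$ pairs $(s,u)$. They contribute $\lesssim K^2M^2/Y^2$. For all remaining terms the Fourier transform $\widehat G_{s,u}(\xi)$ is negligible unless $|\xi|\asymp\Xi$, and it is $O((M/\Xi)^{1/2})$.

\emph{The large sieve.} Take the finite Fourier transform of $\mathbf G$ in its first variable, and apply Poisson summation in $x$. Then $\|\Pi\mathbf G\|^2$ becomes a sum over the orbits $O$ of the action $(j,s,u)\mapsto(\bar\rho j,\rho s,\rho u)$:
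$$\|\Pi\mathbf G\|^2=\frac1{q_1}\sum_O\frac1{|O|}\Big|\sum_{(j,s,u)\bmod q_1\,\in\,O}\widehat G_{s,u}\Big(\frac j{q_1}\Big)\,e\Big(\frac j{q_1}\Big(\frac{k_0}\kappa-\bar\kappa(k_0+1)\Big)\Big)\Big|^2.$$
On each orbit, $j/q_1=j_2/q_2$ in lowest terms for a fixed $q_2\mid q_1$, and $j_2\ll q_2K$. By reciprocity the exponential equals $e(j_2\vartheta)$, where
$$\vartheta=\frac{(k_0+1)\overline{q_2}}\kappa-\frac1{\kappa q_2}.$$
For fixed $\fe$, the first fractions are distinct modulo $1$ and have denominators $O(K)$. So an interval of length $1/(q_2K)$ contains $O(1+K/q_2)$ of the points $\vartheta$. Apply Lemma \ref{tools}(3) for each $\fe$. Then apply Cauchy--Schwarz on the fibres of $O$ over its first coordinate, which have size $|O|/\varphi(q_2)$, and to the values of $s$ in a class modulo $q_1$. The remaining part of \eqref{projection} is thus
\begin{equation}\label{afterLS}
\lesssim\max_{q_2,s,U_1}(K^2+q_2K)\Big(1+\frac{s_1}{q_1}\Big)s_1\mathcal W,\qquad\mathcal W=\frac1{q_2}\sum_{j\in\Z}\sum_{b\bmod q_1}\Big|\sum_{u\equiv b\,(q_1)}\widehat G_{s,u}\Big(\frac j{q_2}\Big)\Big|^2.
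\end{equation}

\emph{The exponential sum.} We show that
\begin{equation}\label{Wbound}
\mathcal W\lesssim UM\Big(1+\min\Big(\frac U{q_1},\Big(\frac M{q_1q_2}\Big)^{1/2}\Big)\Big).
\end{equation}
We may assume $q_2\Xi\gg1$, since otherwise $\mathcal W$ is negligible. Then $q_2^{-1}\sum_j|\widehat G_{s,u}(j/q_2)|^2\ll M$, so $\mathcal W\ll U_1M(1+U_1/q_1)$.

For the other bound apply Lemma \ref{tools}(4). By Poisson summation in $j$, a shift $n\ne0$ gives
$$\sum_{l\in q_2\Z}\sum_u\int G_{s,u+q_1n}(x+l)\overline{G_{s,u}(x)}\,dx.$$
Write $\nabla_lf(x)=f(x+l)-f(x)$. The phase is
$$-\nabla_l\nabla_uf_s(x)-\nabla_{q_1n}f_s(x+l+u)=\nabla_lf_s(x)-\nabla_{l+q_1n}f_s(x+u).$$
The two terms on the left have $x$-derivatives of sizes $T|sl|U_1/M^4$ and $T|sn|q_1/M^3$. So the integral is negligible unless $|l|\asymp Mq_1|n|/U_1$, and then $|l+q_1n|\asymp|l|$.

For such $l$, apply Poisson summation in $u$ and use $x$ and $x+u$ as variables. The phase separates. Both second derivatives have size $\Lambda=T|sl|/M^4$, and $\Lambda U_1^2\asymp\Xi q_1|n|\gg1$. Only the $O(\Lambda M)$ non-zero frequencies of size $\asymp\Lambda M$ matter. For each of them, both variables localize to intervals of length $\lesssim\Lambda^{-1/2}$. So each $l$ contributes $\lesssim M$, and
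$$\mathcal W\lesssim\frac{U_1}{q_1L}\Big(U_1M+\frac{M^2q_1L^2}{q_2U_1}\Big).$$
Choose $L=\min(U_1/q_1,\,U_1(q_2/Mq_1)^{1/2})$. If this is less than $1$, use the previous bound instead. This proves \eqref{Wbound}.

\emph{Collecting terms.} We have $q_1+M^{1/2}\lesssim T^{1/4}$. By \eqref{afterLS} and \eqref{Wbound},
$$\frac{\mathcal V}{K^2M^2\Delta}\lesssim1+\frac{q_1}{s_1^2Y^2}+\Big(1+\frac{q_1}{s_1}\Big)\Big(\frac1R+\frac{T^{1/4}}{RK}+\frac1R\min\Big(\frac U{Q},\frac{M^{1/2}}{Q^{1/2}}\Big)\Big).$$
Now \eqref{ranges} and $K\gg\nu H^{1/2}Y\delta_2^{1/2}$ give
\begin{gather*}
\frac{q_1}{s_1}\asymp\frac JR\lesssim\frac{Y\delta_2^{1/2}}{\nu T^{9/208}},\qquad\frac{T^{1/4}}{RK}\ll\frac1{\nu Y\delta_2^{1/2}},\\
\frac1R\min\Big(\frac UQ,\frac{M^{1/2}}{Q^{1/2}}\Big)\ll\min\Big(\frac\Theta Y,\Big(\frac\Theta Y\Big)^{1/2}\Big).
\end{gather*}
Since $Y\delta_2^{1/2}\le R$ and $\delta_2^{-1}\ll\Theta\ll T^{12/208}$, every term is $\lesssim\Theta^{1/2}\nu^{-2}$.
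\end{proof}

\subsection{The spacing problem}
We first remove $q$ and $\kappa$ from \eqref{centre} by scaling. Put $\lambda_q=(q/H_1)^{1/4}$ and
$$\hat a=a/A,\qquad\hat\sigma=\lambda_q\sigma,\qquad(\hat k,\hat k')=(k,k')/\lambda_q,\qquad(\hat\theta,\hat\theta')=\lambda_q^2(\theta,\theta')/\kappa.$$
Then $|\hat\sigma|\asymp\nu Z$. With $C_0=H_2^2/H_1$, relations \eqref{stationary} and \eqref{centre} become
\begin{equation}\label{scaled}
\begin{gathered}
\hat y=Z\hat a^{-1/4}\sy(\eta),\qquad\hat y'=Z(z\hat a)^{-1/4}\sy(\eta'),\qquad\hat y'-\hat y-\hat\sigma\lesssim Z/R,\\
|\hat k|=C_0|\hat\sigma|z\hat a^{1/2}\sv(\eta),\qquad|\hat k'|=C_0|\hat\sigma|z^{-1/2}\hat a^{1/2}\sv(\eta'),\\
\hat\theta=(\hat y+Tz/\hat k)/\hat k,\qquad\hat\theta'=(\hat y'-T/(z\hat k'))/\hat k'.
\end{gathered}
\end{equation}
For $1\ll\ell\le R$, a \emph{cell of order $\ell$} prescribes $a/A$, $a'/A$, $\eta$, $\eta'$ and $\log|\hat\sigma|$ to within $1/\ell$. By \eqref{derivs} and \eqref{scaled}, $\lesssim\ell^4$ cells contain labels of boxes. A cell determines the \emph{position} $(\log|\hat k|,\log|\hat k'|)$ to within $1/\ell$, and the \emph{frequency} $(\hat\theta,\hat\theta')$ to within $Z'/(\ell KM)$. A given pair $(q,\fd)$ has $\lesssim(R/\ell)^2$ boxes in each cell.

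\begin{Lemma}\label{geometry}
\begin{enumerate}
\item There are $\lesssim\ell^2$ cells with a given position.
\item In the cells with a given position and frequency, $(a,a')$ is confined to $\lesssim\ell/\nu^2$ squares of side $A/\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The position determines $z^{-3/2}\sv(\eta')/\sv(\eta)$. Also $z^{-1/4}\sy(\eta')-\sy(\eta)\lesssim\nu$. So once $\eta$ is chosen, $(\sy\sv^{-1/6})(\eta')$ is known to within $\nu+1/\ell$. By \eqref{derivs} there are $\lesssim\ell(1+\nu\ell)$ choices for $(\eta,\eta')$, and each of them determines $z$. Now substitute $\hat\sigma=\hat y'-\hat y+O(Z/R)$ into the formula for $|\hat k|$. This determines $\hat a^{1/4}$ to within $1/(\nu\ell)$, and leaves $\lesssim\min(\ell,1/\nu)$ choices for $\hat a$. Finally $\hat k$ determines $\hat\sigma$. The total is $\lesssim\ell^2$.

(2) Choose $z$ in $O(\ell)$ ways. The frequency then determines $\hat y$ and $\hat y'$ to within $Z/(\nu\ell)$, and hence $\log|\hat\sigma|$ to within $1/(\nu^2\ell)$. We have
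$$(\sy\sv^{1/2})(\eta)=\frac{\hat y}Z\Big|\frac{\hat k}{C_0\hat\sigma z}\Big|^{1/2}.$$
By \eqref{derivs}, $\eta$ lies in $O(1)$ intervals of length $1/(\nu^2\ell)$. The formula for $|\hat k|$ gives the same conclusion for $\hat a$.
\end{proof}

\begin{Lemma}\label{spacing}
For each $q_1$ we have $\sum_{q_0}\mathcal M\lesssim\Delta A^2R^2\mathcal C$, where
$$\mathcal C=\frac{H^{1/2}Y^2\Theta^{5/2}\delta_2^3}{r\nu^2\delta_1}.$$
\end{Lemma}

\begin{proof}
Majorize the range of $(s,s')$ by a non-negative function with compactly supported Fourier transform. Open the square and apply Poisson summation on the lattice in \eqref{shifts}, whose dual is $q^{-1}\Lambda_\rho$. Then $\sum_{q_0}\mathcal M$ is bounded by $\Delta$ times the following count, taken with weight $\cN^{-2}$. We count triples consisting of two boxes, with the same $q_0,\kappa,k_0,\rho,\square$, and a point $\mathbf j\in\Lambda_\rho$ such that
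\begin{equation}\label{close}
q(\theta_1-\theta_2,\theta_1'-\theta_2')-\mathbf j\lesssim J/R.
\end{equation}
Let $\mathbf p_1,\mathbf p_2\in\Lambda_\rho$ be the pairs $(a,a')$ of the two data. The first box, $\mathbf p_2$ and $\mathbf j$ together determine $\lesssim1$ second boxes.

\emph{Parallel pairs.} Given $\mathbf p_1=(a,a')$, there are $O((a,a'))$ parallel vectors $\mathbf p_2$. By \eqref{fewq}, there are $\lesssim KA^2R^2$ choices for the first box and $\mathbf p_2$ together.

For the second box the position is now fixed, so $\eta$ determines $\sigma$, and then $y_{a',\eta'}$ by \eqref{stationary}. Thus \eqref{centre} and \eqref{close} place $\mathbf j$ within $J/R$ of $O(1)$ curves of length $\lesssim J$. Cover this region by squares of side $q_1^{1/2}$. The weighted count is $\lesssim A^2R^2\mathcal C_1$, where
$$\mathcal C_1=K\Big(1+\frac J{Q^{1/2}}\Big)\Big(1+\frac J{RQ^{1/2}}\Big)\lesssim\frac{KY\delta_2^{1/2}\Theta}{\nu^2}.$$

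\emph{Non-parallel pairs.} Let $n$ be the greatest common divisor of the four entries of $\mathbf p_1,\mathbf p_2$. The non-zero integer $\det(\mathbf p_1,\mathbf p_2)$ is divisible by $\kappa$ and by $n^2q_1$. So for given $\mathbf p_1,\mathbf p_2$ there are $\lesssim1$ choices of $\kappa$ and $q_0$, and then at most $n$ choices of $k_0$.

We use cells of order $\ell=A/(nQ^{1/2})$. Note that $1\ll\ell\ll(HE)^{1/2}<R$. A square of side $A/\ell$ contains $O(\cN)$ points of $n\Lambda_\rho$. It follows that, once $\rho$, $\mathbf j$, the first cell and the square containing $\mathbf p_2$ are fixed, the weighted count is $\lesssim n(R/\ell)^2$.

If $\mathbf j=0$, the two cells have the same position and frequency. There are $O(Q)$ values of $\rho$. By Lemma \ref{geometry}(2), the count is
$$\lesssim\sum_nQ\,\ell^4\frac\ell{\nu^2}\,n\frac{R^2}{\ell^2}\ll A^2R^2\mathcal C_2,\qquad\mathcal C_2=\frac A{Q^{1/2}\nu^2}.$$

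If $\mathbf j\ne0$, choose both cells. By Lemma \ref{geometry}(1) there are $\lesssim\ell^6$ ways to do so. Whatever the values of $\kappa$ and $q_0$, \eqref{close} now places $\mathbf j$ in a fixed rectangle centred at the origin, of length $J$ and width $J/\ell$. A given $\mathbf j=(j,j')$ lies in $\Lambda_\rho$ for at most $(j,j',q_1)$ values of $\rho$. So the number of pairs $(\mathbf j,\rho)$ is
$$\lesssim\sum_{c\mid q_1}c\,\frac Jc\Big(1+\frac J{c\ell}\Big)\lesssim J+\frac{J^2}\ell.$$
The count is therefore
$$\lesssim\sum_n\ell^6\Big(J+\frac{J^2}\ell\Big)n\frac{R^2}{\ell^2}\ll A^2R^2(\mathcal C_3+\mathcal C_4),\qquad\mathcal C_3=\frac{A^2J}{Q^2},\quad\mathcal C_4=\frac{AJ^2}{Q^{3/2}}.$$

Finally, insert $A=H\delta_2/r$, $Q=H/\Theta$, $K=\nu K_0$ and the bound for $J$ in \eqref{ranges}. This gives
$$\frac{\mathcal C_1}{\mathcal C}\lesssim\frac{r\nu}{\delta_1\Theta^{3/2}},\quad\frac{\mathcal C_2}{\mathcal C}\lesssim\frac{\delta_1}{(Y\Theta\delta_2)^2},\quad\frac{\mathcal C_3}{\mathcal C}\lesssim\frac{\nu\delta_1}{rY(\Theta\delta_2)^{1/2}},\quad\frac{\mathcal C_4}{\mathcal C}\lesssim\frac{\delta_1}{\Theta\delta_2}.$$
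All four ratios are $\lesssim1$, because $\Theta\delta_2\gg\Theta\delta_1\gg r$.
\end{proof}

\subsection{Completion of the proof}
There are $O(H_1/r)$ pairs $(q_0,q_1)$. By Cauchy--Schwarz and Lemmas \ref{variance} and \ref{spacing},
$$\mathcal E^2\lesssim\frac{H_1}r\,K^2M^2\Delta\,\Theta^{1/2}\nu^{-2}\cdot Q\Delta A^2R^2\mathcal C.$$
We have $\Delta=R^2M^2Q/(Z'H_1)^2$, and $R^6M^2=X^4H^{3/2}/Y^2$ by \eqref{param}. Hence
$$\Big(\frac{\mathcal E}{KA^2M^2}\Big)^2\lesssim\frac{X^4\delta_2}{(\delta_1\nu Z')^4}=\frac1{\delta_2}\Big(\frac Z{\nu Z'}\Big)^4.$$
The right side is $\gtrsim1$ by \eqref{ranges}. So the sum in \eqref{mainerror} is $\lesssim KA^2M^2\delta_2^{-1/2}(Z/\nu Z')^2$.

Now sum \eqref{secondCS} over $q$ and $\fd$, and apply Cauchy--Schwarz with \eqref{weights}. We obtain
\begin{align*}
\sum_{q,\fd}|\Omega(q,\fd)|&\lesssim\frac{DB^2Z^{1/2}Z'}R\,(H_1KA^2)^{1/2}\,\frac{K^{1/2}AMZ}{\delta_2^{1/4}\nu Z'}\\
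&=\Omega_0A^2K_0\frac{(XH)^{1/2}}R=\Omega_0A^2K_0\frac HE.
\end{align*}
Summing over the dyadic ranges $K$ and $Q$ proves Proposition \ref{Omega}. Proposition \ref{mainprop} and Theorem \ref{main} follow. \qed

\begin{thebibliography}{99}
\bibitem{Agg} K. Aggarwal, \emph{A new subconvex bound for $\rm GL(3)$ $L$-functions in the $t$-aspect}, Int. J. Number Theory 17 (2021); arXiv:1903.09638.
\bibitem{ALM} K. Aggarwal, W. H. Leung and R. Munshi, \emph{Short second moment bound and subconvexity for $\rm GL(3)$ $L$-functions}, arXiv:2206.06517.
\bibitem{BB} V. Blomer and J. Buttcane, \emph{On the subconvexity problem for $L$-functions on $\rm GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{BKY} V. Blomer, R. Khan and M. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. 162 (2013).
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(1/2+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
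\bibitem{DLY} A. Dasgupta, W. H. Leung and M. P. Young, \emph{The second moment of the $GL_3$ standard $L$-function on the critical line}, arXiv:2407.06962.
\bibitem{Han} A. Han, \emph{Subconvexity for ${\rm GL}(3)\times{\rm GL}(2)$ $L$-functions in the ${\rm GL}(2)$ spectral aspect}, arXiv:2612.09870.
\bibitem{HMSS} R. Holowinsky, R. Munshi, P. Sharma and J. Streipel, \emph{Sub-Weyl bound for $GL(2)$ via trivial delta}, arXiv:2503.00656.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53, 2004.
\bibitem{Jac} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem{JS} H. Jacquet and J. A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem{Li} X. Li, \emph{Bounds for ${\rm GL}(3)\times{\rm GL}(2)$ $L$-functions and ${\rm GL}(3)$ $L$-functions}, Ann. of Math. 173 (2011).
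\bibitem{LNQ} Y. Lin, R. Nunes and Z. Qi, \emph{Strong subconvexity for self-dual $\rm GL(3)$ $L$-functions}, Int. Math. Res. Not. (2023).
\bibitem{Mun} R. Munshi, \emph{The circle method and bounds for $L$-functions III: $t$-aspect subconvexity for $\rm GL(3)$ $L$-functions}, J. Amer. Math. Soc. 28 (2015).
\bibitem{Nel} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).
\end{thebibliography}

\end{document}
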